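\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\YY}{\mathsf{Y}}
\newcommand{\qq}{\mathsf{q}}
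\newcommand{\w}{\mathbf{w}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Est}{E_{\mathrm{st}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Mirror symmetry and arithmetic of twisted wild character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove topological mirror symmetry, in the form of an equality of stringy $E$-polynomials, for generic twisted wild character varieties of Langlands dual reductive groups. The genus is arbitrary, and the singularities may have any toral irregular class. Both sides are computed in one algebra, a self-dual enlargement of the Yokonuma--Hecke algebra. As an application we find, in every rank, the $E$-polynomial of the variety of Stokes matrices with prescribed regular monodromy.
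\end{abstract}

\section{Introduction}

\subsection{A problem}

Let $C$ be a compact Riemann surface of genus $g$, and let $G$ and $G^\vee$ be Langlands dual complex reductive groups. The moduli spaces of local systems on $C$ for these two groups are expected to be mirror partners. Hausel and Thaddeus \cite{HT} turned this expectation into a numerical test, the equality of stringy $E$-polynomials, and \cite{H} formulates the test for character varieties. For Higgs bundles and the pair $\SL_n$, $\PGL_n$ the equality was proved by Groechenig, Wyss and Ziegler \cite{GWZ}, and again by Maulik and Shen \cite{MS}.

Witten \cite{W} extended the expectation to connections with irregular singularities. Their monodromy data form the wild character varieties of Boalch \cite{B}. When the exponents involve roots of the local coordinate, or the structure group is twisted by outer automorphisms, one gets the twisted wild character varieties of Boalch and Yamakawa \cite{BY}. For homogeneous singularities on the projective line, a categorical form of the duality is proposed in \cite{BBMY}. We are concerned with the numerical form.

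\begin{problem}\label{problem}
Do twisted wild character varieties of Langlands dual groups pass the test of Hausel and Thaddeus?
\end{problem}

The closest earlier results are computations of ordinary $E$-polynomials and point counts. Hausel, Mereb and Wong \cite{HMW} treat $\GL_n$ and untwisted poles with regular leading term. Shu \cite{Sh} treats tame character varieties of $\GL_n$ twisted by the transpose inverse, and \cite{KNP} treats tame character varieties of groups with connected centre. Trinh \cite{Tr} and Kamgarpour and Whitbread \cite{KW} count points on stacks attached to positive braids by means of Iwahori--Hecke algebras.

A classical twisted example is not covered by these results. For a polynomial $P$ of degree $n$ put
\[
\cS_P:=\{S\in\GL_n(\C)\ \text{upper unitriangular}\ :\ \det(zS-{}^tS)=P(z)\}.
\]
These are the Stokes matrices of semisimple Frobenius manifolds with given monodromy \cite{Du}. When $P$ has distinct roots, the components of $\cS_P$ are symplectic leaves of the Dubrovin--Ugaglia bracket \cite{U}. For $n=3,4$ they are $\SL_2$-character varieties of a punctured torus (see \cite{FW}), whose $E$-polynomials are found in \cite{LMN,LM}. We know of no earlier formula for general $n$.

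\subsection{Main result}

Fix a pinning of the connected reductive group $G$, with maximal torus $T$, Weyl group $W$, character lattice $X$, cocharacter lattice $Y$ and $N>0$ positive roots. A \emph{pole} is a triple $(\beta,\sigma,t)$. Here $\beta=s_1\cdots s_\ell$ is a word in the simple reflections (the Stokes braid), $\sigma$ is a pinned automorphism of $G$, and $t\in T$ (the formal monodromy). We take $k\geq1$ poles $(\beta_i,\sigma_i,t_i)$ such that the $\sigma_i$ generate a finite cyclic group $\Gamma$ and $\sigma_1\cdots\sigma_k=1$. Let $\ell_i$ be the length of $\beta_i$, let $\w_i$ be the image of $\beta_i\sigma_i$ in $W_\Gamma:=W\rtimes\Gamma$, and set
\[
T_i:=T^{\w_i},\qquad r_i:=\dim T_i,\qquad d:=(2g-2+k)\dim G+\sum_i(\ell_i-r_i).
\]
We always assume that the first pole is \emph{wild}, meaning that for some $j$ the positive braid $\beta_1\,\sigma_1(\beta_1)\cdots\sigma_1^{j-1}(\beta_1)$ is left divisible by the half twist $\Delta$. Every toral irregular class gives a wild pole (Remark~\ref{irregular}).

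In Definition~\ref{def} we attach to these data the twisted wild character variety $\M_G$, regarded as a stack, together with a Galois cover $\tM_G\to\M_G$ with group $\prod_i\pi_0(T_i)$. The group $G^\vee$ has the same Weyl group and the same pinned automorphisms as $G$. So the same $\beta_i$ and $\sigma_i$, with any $t_i^\vee\in T^\vee$, define $\M_{G^\vee}$. Our answer to Problem~\ref{problem} is the following.

\begin{theorem}\label{mirror}
Let $(t_i)$ and $(t_i^\vee)$ be generic in the sense of Definition~\ref{generic}. Then $\tM_G$ and $\M_{G^\vee}$ are smooth Deligne--Mumford stacks, empty or of pure dimension $d$, and
\[
\Est(\tM_G)=\Est(\M_{G^\vee}).
\]
In particular $\Est(\M_G)=\Est(\M_{G^\vee})$ when all $T_i$ are connected, for instance when no pole is twisted.
\end{theorem}

The cover cannot be omitted in general, as the first Painlev\'e equation shows (Section~\ref{rankone}).

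Call $\w_i$ \emph{elliptic} if $X^{\w_i}=0$. Call a pole \emph{isoclinic} if some positive power of $\beta\sigma$ is a power of $\Delta^2$ in the extended braid group. This includes the tame poles, for which $\beta$ is empty.

\begin{theorem}\label{closed}
Suppose that all poles are isoclinic and that $\w_1$ is elliptic. Let $m$ be the exponent of $X/(\w_1-1)X$, let $W_m:=(Y/mY)\rtimes W$ and $\nu:=\sum_i\ell_i/2N$. Then, for all $t_i$, the stack $\tM_G$ has trivial stabilizers and
\[
E(\tM_G)=(q-1)^{-\sum r_i}\sum_{\chi\in(\Irr W_m)^\Gamma}c_\chi(q)^{2g-2+k}\,q^{\nu f_\chi}\prod_{i=1}^k\tilde\chi(\w_i).
\]
Here $\tilde\chi$ is any extension of $\chi$ to $W_m\rtimes\Gamma$, and the Schur element $c_\chi$ and the number $f_\chi$ are defined in Section~\ref{yokonuma}.
\end{theorem}

For a partition $\lambda$ of $n$ let $\chi^\lambda$ be the character of $\mathfrak S_n$ attached to it and $c(\lambda)$ the sum of the contents of its boxes. With $w_0$ the longest permutation, put $A_0:=1$ and
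\[
A_n:=\sum_{\lambda\vdash n}\chi^\lambda(1)\,\chi^\lambda(w_0)\,q^{\frac12\left(\binom n2+c(\lambda)\right)}.
\]

\begin{theorem}\label{stokes}
Let $n\geq2$ and $l=\lfloor n/2\rfloor$. Let $P$ be monic of degree $n$ with distinct roots $\xi_1^{\pm1},\dots,\xi_l^{\pm1}$, together with $1$ if $n$ is odd. Then $\cS_P$ is smooth of dimension $\binom n2-l$, and
\[
E(\cS_P)=\frac1{(q-1)^l}\sum_{j=0}^l\binom n{2j}\binom lj\,q^{j(n-2j)}A_{2j}A_{n-2j}.
\]
It has one connected component if $n$ is odd and two if $n$ is even, and its Euler characteristic is $n!$. For the action of $\{\pm1\}^n$ by conjugation one has $\Est([\cS_P/\{\pm1\}^n])=2^{n-2l}E(\cS_P)$.
\end{theorem}

As in \cite{HRV}, we count points over finite fields by a Fourier transform and apply a theorem of Katz. Counts of flags are written as traces in a Hecke algebra, as in \cite{L}. The use of the Yokonuma--Hecke algebra to keep track of the formal monodromy is taken from \cite{HMW}. What we add is a Hecke algebra which counts a point together with an automorphism of it. After the age is absorbed into its generators, this algebra is symmetric in $T$ and $T^\vee$ up to signs (Proposition~\ref{relations}). The symmetry exchanges twisted sectors with isotypic components, as in \cite{HT,GWZ,MS}. The expansion over walks in Section~\ref{walks} is a numerical version of the decompositions of Deodhar \cite{De} and Mellit \cite{Me}.

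We do not treat irregular classes whose centralizer is larger than a torus. Our results concern $E$-polynomials and do not determine individual mixed Hodge numbers.

Section~\ref{general} defines the stacks and computes ages. Section~\ref{hecke} describes the Hecke algebra, and Section~\ref{counting} carries out the count. Theorems~\ref{mirror} and~\ref{closed} are proved in Section~\ref{main}. Section~\ref{examples} contains examples in rank one and the proof of Theorem~\ref{stokes}.

\section{Generalities}\label{general}

\subsection{Stringy $E$-polynomials and counting points}

The $E$-polynomial of a complex variety $Z$ is $E(Z):=\sum(-1)^jh_c^{a,b;j}(Z)\,\mathsf x^a\mathsf y^b$, where the $h_c^{a,b;j}$ are the mixed Hodge numbers of compactly supported cohomology. We write $q=\mathsf{xy}$.

\begin{theorem}[Katz {\cite[Appendix]{HRV}}]\label{katz}
Let $R\subset\C$ be a finitely generated ring and $Z$ a separated $R$-scheme of finite type. Suppose that there is a polynomial $Q$ with $|Z(\F_q)|=Q(q)$ for every homomorphism from $R$ to a finite field $\F_q$. Then $E(Z_\C)=Q(\mathsf{xy})$.
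\end{theorem}

Let a connected linear algebraic group $H$ act with finite stabilizers on a smooth variety $\cU$. Suppose that $h\in H$ fixes $\rho\in\cU$, and write its eigenvalues on $T_\rho\,\cU/\mathrm{Lie}\,H$ as $\exp(2\pi i a_j)$ with $0\leq a_j<1$. The \emph{age} of $(h,\rho)$ is $\sum a_j$. If $I_c$ is the variety of such pairs of age $c$, then
\begin{equation}\label{stringy}
\Est([\cU/H]):=\sum_cq^c\,\frac{E(I_c)}{E(H)}.
\end{equation}
As $H$ is connected, the fraction is the $E$-polynomial of the part $[I_c/H]$ of the inertia stack. So this is the usual stringy, or orbifold, $E$-polynomial, with no twist by a gerbe.

\subsection{Twisted wild character varieties}

\subsubsection{Definition}

We take $G$ split over $\Z$, with Borel subgroup $B=TU$ and rank $r$. The pinning gives lifts $\dot s\in N_G(T)$ of the simple reflections, which satisfy the braid relations and $\dot s^2=\alpha_s^\vee(-1)$. So each $v\in W$ has a lift $\dot v$, and a product of elements $\dot s^{\pm1}$ which lies in $T$ belongs to $Y\otimes\{\pm1\}$.

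The group $G\rtimes\Gamma$ acts on the left of $G/U$, and $T$ acts on the right. For $F=hU$ let $B_F:=hBh^{-1}$. We write $\pos(hU,h'U)=n$, for $n\in N_G(T)$, when $h^{-1}h'\in UnU$. The \emph{label} of $x\in B_F$ at $F$ is the element $y\in T$ with $xF=Fy$.

\begin{definition}\label{def}
For $\beta=s_1\cdots s_\ell$, $\sigma\in\Gamma$ and $D\subset T$, let $\cX(\beta,\sigma,D)$ be the variety of tuples $(\gamma,t,F,F_0,\dots,F_\ell)$ in $G\sigma\times D\times(G/U)^{\ell+2}$ such that
\[
F_0=Ft,\qquad \pos(F_{j-1},F_j)=\dot s_j,\qquad F_\ell=\gamma F.
\]
The group $G$ acts by conjugation on $\gamma$ and by translation on the flags. If $\w$ is the image of $\beta\sigma$ in $W_\Gamma$, then $z\in T$ acts on $\cX(\beta,\sigma,T)$ by
\[
F\mapsto Fz^{-1},\qquad F_j\mapsto F_j\cdot(s_{j+1}\cdots s_\ell\sigma)(z)^{-1},\qquad t\mapsto z\,t\,\w(z)^{-1}.
\]
Let $\cU(D_1,\dots,D_k)\subset G^{2g}\times\prod_i\cX(\beta_i,\sigma_i,D_i)$ be given by
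\begin{equation}\label{relation}
(a_1,b_1)\cdots(a_g,b_g)\,\gamma_1\cdots\gamma_k=1,
\end{equation}
where $(a,b)$ is the commutator. Let $T_i'$ be the subtorus $(\w_i-1)T$. We put $\widetilde\cU:=\cU(\{t_1\},\dots,\{t_k\})$ and $\cU:=\cU(t_1T_1',\dots,t_kT_k')$, and define
\[
\tM_G:=\Big[\widetilde\cU\Big/G\times\prod T_i^\circ\Big],\qquad
\M_G:=\Big[\widetilde\cU\Big/G\times\prod T_i\Big]=[\,\cU/G\times T^k].
\]
\end{definition}

\begin{remark}\label{irregular}
This is the description of Stokes data by flags used in \cite{BBMY,KW}. An irregular class is represented by a polynomial $Q$ in a negative fractional power of the local coordinate, with values in $\mathrm{Lie}\,T$ and no constant term. It is \emph{toral} if no root annihilates $Q$. Along a small, suitably oriented circle the argument of every $\alpha(Q)$ is then strictly increasing, so $Q$ traces out a positive braid $\beta$. After enough turns the path closes up, and one can remove a full rotation from it while keeping all arguments increasing. Hence a power of $\beta\sigma$ is $\Delta^2$ times a positive braid, and the pole is wild. Our proofs use only Definition~\ref{def}.
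\end{remark}

\begin{definition}\label{generic}
The tuple $(t_i)$ is \emph{generic} if the following holds. Whenever a subgroup $\Pi\leq W_\Gamma$ with $X^\Pi\neq0$ and elements $u_i\in W_\Gamma$ satisfy $u_i\w_iu_i^{-1}\in\Pi$ for all $i$, there is $\lambda\in X^\Pi$ with
\[
\lambda\big(u_1(t_1)\cdots u_k(t_k)\big)\neq\pm1 .
\]
\end{definition}

This makes sense over any field. Over $\C$ it defines a dense Zariski open subset of $T^k$, which is all of $T^k$ if some $\w_i$ is elliptic. The case of interest is $X^{W_\Gamma}=0$, which holds for instance when $G$ is semisimple.

\subsubsection{Smoothness and ages}

Let $\rho$ be a point of $\cU$, with flags $F_{i,j}$, and let $B_{i,j}:=B_{F_{i,j}}$. Let $Z(\rho)$ be the group of $x\in G$ which commute with all $a_j,b_j,\gamma_i$ and lie in all $B_{i,j}$. For such $x$ let $y_{i,j}$ be its label at $F_{i,j}$, and $y_i:=y_{i,0}$. Since $x$ preserves relative positions, $y_{i,j-1}=s_{i,j}(y_{i,j})$, where $s_{i,j}$ is the $j$th letter of $\beta_i$. Also $y_{i,\ell_i}=\sigma_i(y_i)$, so $y_i\in T_i$. It follows that $Z(\rho)$ is the stabilizer of $\rho$ in $\M_G$. The stabilizer in $\tM_G$ is the subgroup where $y_i\in T_i^\circ$ for all $i$.

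\begin{lemma}\label{torus}
Over any algebraically closed field, $Z(\rho)$ lies in a maximal torus.
\end{lemma}

\begin{proof}
The Borel subgroups $B_{1,j}$ and their translates by powers of $\gamma_1$ all contain $Z(\rho)$. They form a gallery of type $\beta_1\sigma_1(\beta_1)\cdots$. A braid move replaces a reduced subgallery by the unique gallery of the other type with the same ends. By uniqueness, its terms again contain $Z(\rho)$. As the first pole is wild, braid moves lead to a gallery with two opposite terms.
\end{proof}

Let $N_y$ be the number of positive roots $\alpha$ with $\alpha(y)=1$. For $x\in Z(\rho)$ set $\lambda_{i,j}:=\alpha_{s_{i,j}}(y_{i,j-1})$ and
\begin{equation}\label{age}
\age(x,\rho):=(2g-2+k)(N-N_{y_1})+\tfrac12\,\#\{(i,j):\lambda_{i,j}\neq1\}.
\end{equation}
We use this expression over any field. The notation is justified by the next result.

\begin{proposition}\label{smooth}
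Work over $\C$ and suppose that all the groups $Z(\rho)$ are finite. Then $\M_G$ and $\tM_G$ are smooth of dimension $d$ at every point. The number \eqref{age} is the age of $(x,\rho)$, and it is an integer.
\end{proposition}

\begin{proof}
Choose a nondegenerate symmetric form on $\g=\mathrm{Lie}\,G$ which is invariant under $G\rtimes\Gamma$. Let $\uu_{i,j}$ be the Lie algebra of the unipotent radical of $B_{i,j}$. A point of $\cX_i:=\cX(\beta_i,\sigma_i,\{t_i\})$ is obtained by choosing $F$, then each $F_j$ with $j\geq1$ in an affine line, and then $\gamma_i$ in a coset of the stabilizer of $F$. So $\cX_i$ is smooth of dimension $\dim G+\ell_i$.

The image of $d\gamma_i\,\gamma_i^{-1}$ contains $(1-\Ad\gamma_i)\g$, by equivariance. It also contains each $\uu_{i,j}$, because $\gamma_i,F_{j+1},\dots,F_{\ell_i}$ may be multiplied on the left by an element fixing $F_j$. For a commutator $(a,b)$, the orthogonal complement of the corresponding image is the common centralizer of $a$ and $b$ in $\g$ \cite{Go}. Now let $\xi$ be orthogonal to the image of the differential of the left side of \eqref{relation}. Varying the factors in turn from left to right, we find that $\xi$ is fixed by all $a_j,b_j,\gamma_i$ and lies in all $\uu_{i,j}^\perp=\mathrm{Lie}\,B_{i,j}$. So $\xi\in\mathrm{Lie}\,Z(\rho)=0$. This proves smoothness and the value of the dimension.

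The same description shows that $x$ acts on the tangent space of $\cX_i$ as on $\g\oplus\bigoplus_j\lambda_{i,j}$, the $j$th line being $\uu_{i,j-1}/(\uu_{i,j-1}\cap\uu_{i,j})$. So, up to trivial summands, the tangent space of $\M_G$ is the virtual representation
\[
(2g-2+k)[\g]+\sum_{i,j}[\lambda_{i,j}].
\]
We have $[\uu_{i,j-1}]-[\uu_{i,j}]=[\lambda_{i,j}]-[\lambda_{i,j}^{-1}]$, and $\gamma_i$ identifies $\uu_{i,0}$ with $\uu_{i,\ell_i}$. Summing over $j$ shows that the multiset of the $\lambda_{i,j}$ is stable under inversion. Hence the age is half the number of eigenvalues different from $1$, which is \eqref{age}.

It remains to see that an even number of the $\lambda_{i,j}$ equal $-1$. The $(-1)$-eigenspace $\g^-$ of $x$ is nondegenerate, and the spaces $\uu_{i,j}\cap\g^-$ are isotropic of half its dimension. Two consecutive ones meet in codimension one if $\lambda_{i,j}=-1$, and coincide otherwise. So $\det(\gamma_i|\g^-)=(-1)^{\#\{j:\lambda_{i,j}=-1\}}$. The product of these determinants is $1$ by \eqref{relation}.
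\end{proof}

\section{Hecke algebras}\label{hecke}

In this section and the next, $G,B,T,U$ denote groups of $\F_q$-points.

\subsection{Definitions and conventions}

Let $M$ be the set of pairs $(x,F)$ with $F\in G/U$ and $x\in B_F$ semisimple. The group $G\rtimes\Gamma$ acts on $M$, and so on $V:=\C[M]$. Let $\cA$ be the crossed product by $G$ of the algebra of functions on the semisimple elements of $G$. It has a basis $\delta_xh$, with $h\in G$, and it acts on $V$, where $\delta_x$ projects onto the pairs with first entry $x$. We study the algebra
\[
\HH:=\End_\cA V.
\]
Its elements are the $G$-invariant kernels $K(x;F,F')$ with $(x,F),(x,F')\in M$, multiplied by convolution with $x$ fixed. The direct factor where $x=1$ is the Yokonuma--Hecke algebra \cite{Y}.

The algebra $\cA$ is semisimple, so $V=\bigoplus_\chi L_\chi\otimes E_\chi$, where the $E_\chi$ are the simple $\HH$-modules, with characters $\chi$, and the $L_\chi$ are distinct simple $\cA$-modules. Each $L_\chi$ is induced from an irreducible character $\psi$ of a centralizer $G_x$. If $y$ is a label of $x$, then $N_y$ depends only on $\chi$, and we put
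\begin{equation}\label{schur}
c^0_\chi:=\frac{|G|}{\dim L_\chi}=\frac{|G_x|}{\psi(1)},\qquad c_\chi:=q^{N-N_y}c^0_\chi .
\end{equation}
The cyclic group $\Gamma$ permutes the summands of $V$. On a stable summand it acts by the tensor product of actions on $L_\chi$ and on $E_\chi$. This extends $\chi$ to a character $\tilde\chi$ of $\HH\rtimes\Gamma$.

\subsection{A self-dual presentation}

For $n\in N_G(T)$ let $K_n$ be the indicator function of $\pos(F,F')=n$. For $y\in T$ let $1_y$ be the projection onto the pairs of label $y$. If $n$ lies over $v\in W$, let $\ell_y(n)$ count the roots $\alpha>0$ with $v^{-1}\alpha<0$ and $\alpha(y)\neq1$. Set
\[
\TT_n:=\sum_{y\in T}q^{\ell_y(n)/2}\,1_yK_n,\qquad \TT_s:=\TT_{\dot s},\qquad \TT_\beta:=\TT_{s_1}\cdots\TT_{s_\ell}.
\]
For $t\in T$ we have $\TT_t\TT_n=\TT_{tn}$ and $\TT_n\TT_t=\TT_{nt}$. The elements $1_y$ and $\TT_t$ generate the algebra of functions on
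\[
\Omega:=T\times\Irr T=(Y\otimes\F_q^\times)\times(X\otimes\Irr\F_q^\times),
\]
where $\TT_t$ is the function $(y,\theta)\mapsto\theta(t)$. We write $1_\omega$ for its primitive idempotents. For a root $\alpha$ let $e_\alpha$ be the indicator function of the set where $\alpha(y)=1$ and $\theta\circ\alpha^\vee=1$. This set is fixed pointwise by $s_\alpha$.

\begin{proposition}\label{relations}
The elements $1_\omega\TT_{\dot v}$, for $\omega\in\Omega$ and $v\in W$, form a basis of $\HH$. Let $n$ lie over $v$, and let $\phi$ be a function on $\Omega$. Then $\TT_n\phi=v(\phi)\TT_n$, and
\begin{equation}\label{product}
\TT_n\TT_s=\begin{cases}\TT_{n\dot s}&\text{if }vs>v,\\ q\,\TT_{n\dot s}+(q-1)\,e_{v\alpha_s}\TT_n&\text{if }vs<v.\end{cases}
\end{equation}
Conjugation by $\sigma\in\Gamma$ sends $\phi\TT_n$ to $\sigma(\phi)\TT_{\sigma(n)}$.
\end{proposition}

\begin{proof}
A pair of flags is conjugate to $(U,nU)$ for a unique $n$. A semisimple element of $B\cap nBn^{-1}$ is conjugate under $U\cap nUn^{-1}$ to its image in $T$, because $T$ is a Hall subgroup of this solvable group. So the $1_yK_n$ form a basis. The labels of $x$ at two flags in position $n$ are $y$ and $v^{-1}(y)$, which gives the commutation rule.

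Let $vs>v$. Two flags in position $n\dot s$ have a unique intermediate flag in positions $n$ and $\dot s$. Its Borel subgroup is determined by the two outer ones, so it contains every $x$ that they contain. Thus $K_nK_{\dot s}=K_{n\dot s}$, and the exponents $\ell_y$ add. This is the first case of \eqref{product}.

The second case follows from the first and the relation
\begin{equation}\label{quadratic}
\TT_s^2=q\,\TT_{\dot s^2}+(q-1)\,e_{\alpha_s}\TT_s .
\end{equation}
To check it we may take $F=U$ and $x=y\in T$. Suppose that $\alpha_s(y)=1$. Then $y$ lies in every Borel subgroup on the line of type $s$ through $B$, so we have Yokonuma's relation \cite{Y}
\[
1_yK_{\dot s}^2=1_y\Big(qK_{\dot s^2}+\sum_{a\in\F_q^\times}K_{\alpha_s^\vee(a)}K_{\dot s}\Big).
\]
Suppose that $\alpha_s(y)\neq1$. Then $y$ lies in just two Borel subgroups on that line, so $1_yK_{\dot s}^2=1_yK_{\dot s^2}$, and the normalization of $\TT_s$ supplies the factor $q$. Both cases agree with \eqref{quadratic}. The last assertion is clear.
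\end{proof}

Apart from the signs $\TT_{\dot s^2}$, these relations do not change when the two factors of $\Omega$ are exchanged, along with roots and coroots. They are those of a monodromic Hecke algebra (see \cite{LY}), with one monodromy parameter in each of two dual tori.

\subsection{Traces}

Define a linear form $\tau$ on $\HH$ by $\tau(1_y\TT_n)=\delta_{n,1}/|U|$. Equivalently, $\tau(1_\omega\TT_{\dot v})=\delta_{v,1}/|B|$.

\begin{lemma}\label{trace}
One has $\tau=\sum_\chi\chi/c_\chi$. The basis dual to $1_\omega\TT_{\dot v}$ with respect to $\tau$ is $|B|\,q^{-\ell(v)}\,\TT_{\dot v^{-1}}1_\omega$.
\end{lemma}

\begin{proof}
There are $|G/U|\,q^{N-N_y}$ pairs of label $y$. So
\[
\tau(1_y\TT_n)=\frac{q^{N_y-N}}{|G|}\tr(1_y\TT_n,V)=\sum_\chi\frac{\chi(1_y\TT_n)}{c_\chi}
\]
by \eqref{schur}. Exactly $q^{\ell(v)-\ell_y(n)}$ flags $F'$ satisfy $\pos(U,F')=n$ and $y\in B_{F'}$. Hence $\tau(1_y\TT_n\TT_{n'})=\delta_{nn',1}\,q^{\ell(v)}/|U|$, and the second assertion follows.
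\end{proof}

For $h_i\in\HH\sigma_i$ we define
\[
\cZ(h_1,\dots,h_k):=\sum_{\chi\in(\Irr\HH)^\Gamma}c_\chi^{2g-2+k}\prod_{i=1}^k\tilde\chi(h_i).
\]
This does not depend on the extensions $\tilde\chi$, since $\sigma_1\cdots\sigma_k=1$. In the next lemma $b$ and $b'$ run over a basis of $\HH$, and $b^\vee$ denotes the dual basis.

\begin{lemma}\label{statesum}
Let $\av(h):=\sum_bbhb^\vee$ and $\eta:=\sum_{b,b'}bb'b^\vee b'^\vee$. Then
\[
\cZ(h_1,\dots,h_k)=\tau\big(h_1\av(h_2)\cdots\av(h_k)\,\eta^g\big).
\]
\end{lemma}

\begin{proof}
Neither $\av$ nor $\eta$ depends on the basis, so we may use matrix units. In the block of $\chi$, the dual of a matrix unit is $c_\chi$ times its transpose. Thus $\av(h_i)$ commutes with the block idempotents and vanishes on the blocks moved by $\sigma_i$. As $\sigma_2,\dots,\sigma_k$ generate $\Gamma$, only $\Gamma$-stable blocks contribute. On such a block $\av(h_i)$ acts on $E_\chi$ by the scalar $c_\chi\tilde\chi(h_i)$, and $\eta$ acts by $c_\chi^2$. Now apply Lemma~\ref{trace}.
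\end{proof}

\subsection{Character values at isoclinic braids}\label{yokonuma}

Fix $m\geq1$. If $2m\mid q-1$, the idempotents $1_{(1,\theta)}$ with $\theta^m=1$ cut out a direct factor of $\HH$ in which $\TT_{\dot s^2}=1$. It is the specialization at $\qq=q$ of a $\C[\qq^{\pm1}]$-algebra $\YY$. This algebra is generated by the functions $\phi$ on $X/mX$ and elements $\TT_s$, subject to the braid relations and
\[
\TT_s\phi=s(\phi)\TT_s,\qquad \TT_s^2=\qq+(\qq-1)e_{\alpha_s}\TT_s .
\]
The elements $1_\theta\TT_{\dot v}$ span $\YY$, and they form a basis because they do so for infinitely many $q$. For the same reason $\tau$ and its dual basis are defined over $\C(\qq)$, with $|B|$ replaced by $\qq^N(\qq-1)^r$.

At $\qq=1$ the algebra $\YY$ becomes $\C[W_m]$, and $e_\alpha$ becomes the average over the subgroup of $Y/mY$ generated by $\alpha^\vee$. Extend scalars to Puiseux series in $\qq-1$. By Tits's deformation theorem \cite[7.4.6]{GP}, the algebras $\YY$ and $\YY\rtimes\Gamma$ become split semisimple, and their irreducible characters specialize bijectively to those of $W_m$ and $W_m\rtimes\Gamma$. For $\chi\in\Irr W_m$ let $\chi_\qq$ be the corresponding character of $\YY$. Define $c_\chi(\qq)$ by $\tau=\sum\chi_\qq/c_\chi(\qq)$, and set
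\[
f_\chi:=N+\sum_{\alpha>0}\frac{\chi(e_\alpha s_\alpha)}{\chi(1)}.
\]

The following argument is Springer's \cite[9.2.2]{GP}. It was applied to roots of the full twist in \cite{BM}, and to the Yokonuma--Hecke algebra of $\GL_n$ in \cite{HMW}.

\begin{lemma}\label{springer}
Let $\chi$ be $\Gamma$-stable, and let $\beta\sigma$ be isoclinic of length $\ell$ with image $\w$. Then
\[
\tilde\chi_\qq(\TT_\beta\sigma)=\qq^{\ell f_\chi/2N}\,\tilde\chi(\w).
\]
\end{lemma}

\begin{proof}
The element $\TT_s$ commutes with $e_{\alpha_s}$. Its eigenvalues lie in $\{\qq,-1\}$ on the image of $e_{\alpha_s}$, and in $\{\pm\qq^{1/2}\}$ on the kernel. Comparing multiplicities with those at $\qq=1$ gives $\det\TT_s^2=\qq^{\chi(1)+\chi(e_{\alpha_s}s)}$. The letters of $\Delta$ can be matched with the reflections of $W$, each with a conjugate one. So $\det\TT_\Delta^2=\qq^{\chi(1)f_\chi}$. The element $\TT_\Delta^2$ is central and specializes to $1$, so it acts by $\qq^{f_\chi}$. Hence the eigenvalues of $\qq^{-\ell f_\chi/2N}\TT_\beta\sigma$ are roots of unity, and their sum may be computed at $\qq=1$.
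\end{proof}

\section{Counting on twisted wild character varieties}\label{counting}

\subsection{Counting points with automorphisms}

Let $A_i$ and $D_i$ be subsets of $T$. Consider the pairs $(x,\rho)$ over $\F_q$ such that $\rho\in\cU(D_1,\dots,D_k)$, $x\in Z(\rho)$ and $y_i\in A_i$ for all $i$. Let $\cN(A,D)$ be the sum of $q^{\age(x,\rho)}$ over these pairs.

\begin{proposition}\label{count}
With $\phi_i:=\sum_{y\in A_i,\,t\in D_i}1_y\TT_t$ one has
\[
\frac{\cN(A,D)}{|G|}=\cZ(\phi_1\TT_{\beta_1}\sigma_1,\dots,\phi_k\TT_{\beta_k}\sigma_k).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{torus} only semisimple $x$ occur. For $\gamma\in G\sigma_i$ put $n_i(x,\gamma):=\tr(\delta_x\,\phi_i\TT_{\beta_i}\gamma,V)$. This vanishes unless $\gamma$ commutes with $x$. If it does, then $n_i(x,\gamma)$ counts the points of $\cX(\beta_i,\sigma_i,D_i)$ with monodromy $\gamma$ such that all $B_{i,j}$ contain $x$ and $y_i\in A_i$. Each point is weighted by $q^{\frac12\#\{j:\lambda_{i,j}\neq1\}}$.

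In $\cA\rtimes\Gamma$ form the elements
\[
\Theta_i:=\sum_{x}\sum_{\gamma\in G\sigma_i}n_i(x,\gamma)\,\gamma^{-1}\delta_x,\qquad
\Theta_0:=\sum_x\sum_{a,b\in G_x}(a,b)^{-1}\delta_x .
\]
Let $\tau_\cA(\delta_xh):=\delta_{h,1}$. Then $\tau_\cA(\Theta_k\cdots\Theta_1\Theta_0^g)$ is the sum defining $\cN(A,D)$, except that the first term of \eqref{age} is left out of the weights.

The form $\tau_\cA$ is the regular character of $\cA$ divided by $|G|$. So $L_\chi$ has Schur element $c^0_\chi$, and its block idempotent has trace $|G|/(c_\chi^0)^2$. The basis dual to $\delta_xh$ is $h^{-1}\delta_x$. For any $\Psi\in\End L_\chi$, the element $\sum_{x,h}\tr(\delta_xh\Psi,L_\chi)\,h^{-1}\delta_x$ therefore acts by $c^0_\chi\Psi$ on $L_\chi$, and by zero on the other simple modules.

Only the $\sigma_i$-stable summands of $V$ contribute to $n_i$. Hence only $\Gamma$-stable blocks contribute to the product of the $\Theta_i$. For such a block we take $\Psi=\sigma_i$, and find that $\Theta_i$ acts on $L_\chi$ by $c^0_\chi\,\tilde\chi(\phi_i\TT_{\beta_i}\sigma_i)$. Frobenius's commutator formula for $G_x$ shows that $\Theta_0$ acts by $(c^0_\chi)^2$. So the block of $\chi$ contributes
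\[
|G|\,(c^0_\chi)^{2g-2+k}\prod_i\tilde\chi(\phi_i\TT_{\beta_i}\sigma_i).
\]
The first term of \eqref{age} is a class function of $x$. Restoring it replaces $c^0_\chi$ by $c_\chi$.
\end{proof}

\subsection{An expansion over walks}\label{walks}

Let $\Pi$ be a subgroup of $W_\Gamma$ and $\Sigma$ a set of reflections of $W$ lying in $\Pi$. We write $\Omega(\Pi,\Sigma)$ for the set of $\omega\in\Omega^\Pi$ such that $e_\alpha(\omega)=1$ whenever $s_\alpha\in\Sigma$. It is the product of a subgroup of $T$ and a subgroup of $\Irr T$.

\begin{lemma}\label{expansion}
There is a finite family of tuples $(a_p,\Pi_p,\Sigma_p,u_{p,1},\dots,u_{p,k})$, with $a_p\in\Z$ and $u_{p,i}\w_iu_{p,i}^{-1}\in\Pi_p$, and there are $\epsilon_p\in Y\otimes\{\pm1\}$, such that for all functions $\phi_i$ on $\Omega$
\begin{equation}\label{expand}
\frac{\cZ(\phi_1\TT_{\beta_1}\sigma_1,\dots,\phi_k\TT_{\beta_k}\sigma_k)}{(q-1)^{\sum r_i}}
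=\sum_pq^{a_p}(q-1)^{d-2a_p}\sum_{\omega=(y,\theta)\in\Omega(\Pi_p,\Sigma_p)}\theta(\epsilon_p)\prod_i\phi_i(u_{p,i}^{-1}\omega).
\end{equation}
The family does not depend on $q$, and it is the same for $G$ and for $G^\vee$.
\end{lemma}

\begin{proof}
We have $1_\omega\TT_{\beta_i}\sigma_i=\TT_{\beta_i}\sigma_i1_{\w_i^{-1}\omega}$, so this element has trace zero unless $\w_i\omega=\omega$. We may therefore multiply $\phi_i$ by the indicator function of $\Omega^{\w_i}$.

Insert the dual bases of Lemma~\ref{trace} into Lemma~\ref{statesum}. We get a sum over $2g+k-1$ pairs $(\omega_j,v_j)$, with coefficient $|B|^{2g+k-1}q^{-\sum\ell(v_j)}$. Fix the $v_j$ and reduced words for them. Write each $\TT_{\dot v_j^{-1}}$ as a product of generators $\TT_s$ and one $\TT_\epsilon$ with $\epsilon\in Y\otimes\{\pm1\}$. Move all functions to the left, and all $\sigma_i$ to the right, where they cancel. This leaves a function times a word in the $\TT_s$ of length $L=\sum\ell_i+2\sum\ell(v_j)$.

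In this process $\phi_i$ becomes $u_i(\phi_i)$ for some $u_i\in W_\Gamma$. The two occurrences of $1_{\omega_j}$ become $1_{u_j'\omega_j}1_{u_j''\omega_j}$, whose sum over $\omega_j$ is the indicator function of the fixed set of $u_j'u_j''^{-1}$.

Now expand the word from left to right by \eqref{product}. The terms correspond to walks in $W$ which start at $1$. A step goes up with factor $1$, goes down with factor $q$, or stays in place with factor $(q-1)e_\alpha$ for some root $\alpha$. The form $\tau$ kills the walks which do not end at $1$. On the others it sums the resulting function over $\Omega$ and divides by $|B|$.

Let $p$ record the $v_j$ and a closed walk. Let $\Sigma_p$ consist of the reflections $s_\alpha$ coming from its stationary steps. Let $\Pi_p$ be generated by $\Sigma_p$, the $u_i\w_iu_i^{-1}$ and the $u_j'u_j''^{-1}$. All of this is defined in terms of $W_\Gamma$ and its simple reflections. A closed walk with $b$ downward steps has $L-2b$ stationary ones. So its coefficient on the left of \eqref{expand} is
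\[
|B|^{2g-2+k}\,q^{\,b-\sum\ell(v_j)}\,(q-1)^{L-2b-\sum r_i}.
\]
This equals $q^{a_p}(q-1)^{d-2a_p}$ with $a_p=(2g-2+k)N+b-\sum\ell(v_j)$.
\end{proof}

\subsection{Counting formulas for generic formal monodromy}

Let $e:=|W_\Gamma|$, and let $\mathcal P$ be the set of indices $p$ with $X^{\Pi_p}=0$. This condition is equivalent to $Y^{\Pi_p}=0$. For $p\in\mathcal P$ let $\kappa_p(Y)$ be the order of the group
\[
\{y\in(Y/eY)^{\Pi_p}\ :\ \langle\alpha,y\rangle\equiv0\bmod e\ \text{ whenever }s_\alpha\in\Sigma_p\}.
\]
Let $\kappa_p^\circ(Y)$ be the order of its subgroup of elements which lie in the image of $u_{p,i}(Y^{\w_i})$ for all $i$. Define $\kappa_p(X)$ and $\kappa^\circ_p(X)$ in the same way, with coroots in place of roots.

We write $\widetilde\cN$ for $\cN(A,D)$ when $A_i=T_i^\circ(\F_q)$ and $D_i=\{t_i\}$, and $\cN$ for it when $A_i=T$ and $D_i=t_iT_i'(\F_q)$.

\begin{theorem}\label{final}
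Suppose that $2e\mid q-1$, that $(t_i)$ is generic over $\F_q$, and that each $t_i$ is an $e$th power in $T$. Then $x^e=1$ for all $\F_q$-rational $\rho\in\widetilde\cU$ and $x\in Z(\rho)$, and
\begin{align}
\frac{\widetilde\cN}{|G|\,(q-1)^{\sum r_i}}&=\sum_{p\in\mathcal P}\kappa_p^\circ(Y)\,\kappa_p(X)\,q^{a_p}(q-1)^{d-2a_p},\label{first}\\
\frac{\cN}{|G|\,|T|^k}&=\sum_{p\in\mathcal P}\kappa_p(Y)\,\kappa^\circ_p(X)\,q^{a_p}(q-1)^{d-2a_p}.\label{second}
\end{align}
\end{theorem}

\begin{proof}
We combine Proposition~\ref{count} with \eqref{expand}. If $D_i=\{t_i\}$, then $\phi_i(y,\theta)$ is $\theta(t_i)$ for $y\in A_i$, and zero otherwise. In the case of $\cN$, the value $\phi_i(y,\theta)$ is $(q-1)^{r-r_i}\theta(t_i)$ if $\theta$ is trivial on $T_i'(\F_q)$, and zero otherwise. The character lattice of $T/T_i'$ is $X^{\w_i}$, so this condition says that $\theta\in X^{\w_i}\otimes\Irr\F_q^\times$.

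In each case, then, the inner sum of \eqref{expand} contains as a factor the sum of
\[
\theta\big(\epsilon_p\,u_{p,1}(t_1)\cdots u_{p,k}(t_k)\big)
\]
over a group of characters $\theta$ which contains $X^{\Pi_p}\otimes\Irr\F_q^\times$. If $p\notin\mathcal P$, this sum vanishes by genericity, since $\lambda(\epsilon_p)=\pm1$ for all $\lambda\in X$.

Let $p\in\mathcal P$. The sum of the elements of $\Pi_p$ acts by zero on $X$ and on $Y$, so $\Omega^{\Pi_p}$ is killed by $e$. Thus $\Omega^{\Pi_p}$ lies in the $e$-torsion subgroup of $\Omega$, which is isomorphic to $Y/eY\times X/eX$. As $\epsilon_p$ and the $t_i$ are $e$th powers, all the values of $\theta$ which occur are $1$. What remains is the number of admissible pairs $(y,\theta)$. The sublattices $Y^{\w_i}$ and $X^{\w_i}$ are saturated, so this number is the one in \eqref{first} or \eqref{second}.

Finally take $A_1=\{y:y^e\neq1\}$, $A_i=T$ for $i>1$, and $D_i=\{t_i\}$. We have just seen that every term of \eqref{expand} vanishes. Since $\cN(A,D)$ is a sum of positive terms, it is an empty sum. A semisimple $x$ is conjugate to its label, so the first assertion follows.
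\end{proof}

\section{Main theorems}\label{main}

\subsection{Mirror symmetry}

\begin{proof}[Proof of Theorem~\ref{mirror}]
Choose a finitely generated ring $R\subset\C$ which contains $1/2e$ and a primitive $2e$th root of unity, and over which each $t_i$ is an $e$th power. For each of the finitely many conditions of Definition~\ref{generic}, pick $\lambda$ satisfying it and invert $\lambda(\prod u_i(t_i))^2-1$ in $R$. The varieties of Definition~\ref{def} have evident models over $R$, and Theorem~\ref{final} applies to every homomorphism $R\to\F_q$.

Suppose that $\rho\in\widetilde\cU(\C)$ and $x\in Z(\rho)$ satisfy $x^e\neq1$. Enlarge $R$ so that $\rho$ and $x$ are defined over it and $x^e\neq1$ in every residue field. Reduction modulo a maximal ideal contradicts Theorem~\ref{final}. So $Z(\rho)$ has finite exponent, and it is finite by Lemma~\ref{torus}. Proposition~\ref{smooth} now gives smoothness and the dimension.

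Let $I_c$ be as in \eqref{stringy}, for the action of the connected group $H=G\times\prod T_i^\circ$ on $\widetilde\cU$. The function \eqref{age} is constructible over $R$, and over $\C$ its values are nonnegative integers. So, after enlarging $R$, the variety $\bigsqcup_cI_c\times\mathbb A^c$ has a model with exactly $\widetilde\cN$ points over each $\F_q$. By \eqref{first} this number is a fixed rational function of $q$. That function takes integer values at infinitely many integers, so it is a polynomial.

Theorem~\ref{katz}, applied to this variety and to $H$, shows that $\Est(\tM_G)$ is the right side of \eqref{first}. The same argument for $G\times T^k$ acting on $\cU$ shows that $\Est(\M_G)$ is the right side of \eqref{second}. Passing to $G^\vee$ exchanges $X$ with $Y$ and roots with coroots, and it preserves $d$ and the family of Lemma~\ref{expansion}. So it takes the right side of \eqref{second} to that of \eqref{first}.
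\end{proof}

\begin{corollary}
For generic $(t_i)$, the polynomials $\Est(\M_G)$ and $\Est(\tM_G)$ do not depend on $(t_i)$, and they satisfy $\Est(q)=q^d\Est(1/q)$.
\end{corollary}

\begin{proof}
This is visible in \eqref{first} and \eqref{second} once we know that $d$ is even. On $X$ we have $(-1)^{r-r_i}=\det\w_i=(-1)^{\ell_i}\det\sigma_i$. Hence $(-1)^d=\prod_i\det\sigma_i=1$.
\end{proof}

\subsection{The closed formula}

\begin{proof}[Proof of Theorem~\ref{closed}]
Every $(t_i)$ is generic, and $T_1^\circ=1$. So an automorphism of a point of $\tM_G$ is semisimple with label $1$, and hence trivial. By the proof above and Proposition~\ref{count}, the value of $(q-1)^{\sum r_i}E(\tM_G)$ at the order of a residue field of $R$ is
\[
\cZ(\phi_1\TT_{\beta_1}\sigma_1,\dots,\phi_k\TT_{\beta_k}\sigma_k),
\]
where the $\phi_i$ are those belonging to $\widetilde\cN$.

As in the proof of Lemma~\ref{expansion}, we may restrict $\phi_1$ to the pairs $(1,\theta)$ with $\w_1\theta=\theta$. Such $\theta$ satisfy $\theta^m=1$, and $m$ divides the order of $\w_1$, hence $e$. So only the characters of the direct factor described in Section~\ref{yokonuma} contribute. On that factor each of the original $\phi_i$ equals $1$.

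By Lemma~\ref{statesum} our number is therefore the value at $\qq=q$ of the rational function
\[
\tau\big(\TT_{\beta_1}\sigma_1\av(\TT_{\beta_2}\sigma_2)\cdots\av(\TT_{\beta_k}\sigma_k)\,\eta^g\big),
\]
computed in $\YY$. The proof of Lemma~\ref{statesum} also applies to $\YY$ over the field of Puiseux series. It identifies this function with $\sum_\chi c_\chi(\qq)^{2g-2+k}\prod_i\tilde\chi_\qq(\TT_{\beta_i}\sigma_i)$. Lemma~\ref{springer} finishes the proof.
\end{proof}

\section{Examples}\label{examples}

\subsection{Rank one}\label{rankone}

Let $g=0$, $k=1$ and $\beta_1=s^5$, which is the case of the first Painlev\'e equation. Here $d=2$ and $m=2$.

For $G=\SL_2$ the algebra $\YY$ has four characters. Two of them send $\TT_s$ to $q$ and $-1$, with Schur elements $q(q^2-1)$ and $q^2-1$. The other two send $\TT_s$ to $\pm q^{1/2}$ and have equal Schur elements, so their contributions cancel. Thus
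\[
\Est(\M_{\PGL_2})=E(\tM_{\SL_2})=\frac{q^5}{q(q^2-1)}-\frac1{q^2-1}=q^2+1.
\]
For $G=\PGL_2$ we have $e_\alpha=1$ on $X/2X$, and $\YY$ is a product of two Iwahori--Hecke algebras. So
\[
\Est(\M_{\SL_2})=E(\tM_{\PGL_2})=2(q^2+1).
\]
In particular $\Est(\M_{\SL_2})\neq\Est(\M_{\PGL_2})$, and the cover in Theorem~\ref{mirror} is needed.

\subsection{Stokes matrices}

\begin{proof}[Proof of Theorem~\ref{stokes}]
Let $G=\GL_n$. The transpose inverse is conjugation by an element $\vartheta=t_1\dot w_0\sigma$, where $\sigma$ is a pinned involution and $t_1\in T$. Conjugacy of the elements $h\vartheta$ under $G$ is congruence of the matrices $h$.

The invertible $h$ for which $h^{-1}\,{}^th$ has characteristic polynomial $P$ form a single congruence class. Indeed, the bilinear form $h$ pairs each eigenline of $h^{-1}\,{}^th$ only with the eigenline for the inverse eigenvalue. So the class contains an antidiagonal matrix $h_0$, whose isometry group is
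\[
T^\sigma=\{z\in T:z_iz_{n+1-i}=1\}.
\]
Write $(h_0\vartheta)^{-1}=t_2\sigma$ with $t_2\in T$. We take $g=0$ and the two poles $(\Delta,\sigma,t_1)$ and $(\emptyset,\sigma,t_2)$. Both are isoclinic, and the first is wild. Moreover $\w_1=-1$ on $X$, so that $T_1=\{\pm1\}^n$ and $m=2$. Also $r_2=l$ and $\nu=1/2$.

A point of $\cX_1$ with $F=U$ is an element of $U\vartheta U$, and it is conjugate by a unique element of $U$ to some $S\vartheta$ with $S\in U$. So $\cX_1\cong G\times U$. The element $(t_2\sigma)^2$ is regular semisimple, so $U$ acts simply transitively on $Ut_2\sigma$ by conjugation. Hence $\cX_2$ is a $T^\sigma$-torsor over the class of $t_2\sigma$. It follows that $\widetilde\cU/G$ is the $T^\sigma$-torsor over $\cS_P$ of pairs $(S,h)$ with $hh_0\,{}^th=S$, and that $\M_G=[\cS_P/\{\pm1\}^n]$.

If $n$ is even, then $T^\sigma$ is connected and $\tM_G=\cS_P$. If $n$ is odd, then $\det$ identifies $\pi_0(T^\sigma)$ with $\{\pm1\}$. As $(\det h)^2$ is constant, $\tM_G$ is then two copies of $\cS_P$. The pair $(G,\sigma)$ is its own dual, so Theorem~\ref{mirror} gives smoothness, the dimension and the last assertion.

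Next we apply Theorem~\ref{closed}. The element $\w_1=w_0\sigma$ is a central involution of $W_2\rtimes\Gamma$. So every $\chi\in\Irr W_2$ is stable and has an extension in which $\w_1$ acts trivially. This gives
\[
2^{n-2l}(q-1)^lE(\cS_P)=\sum_{\chi\in\Irr W_2}\chi(1)\,\chi(w_0)\,q^{f_\chi/2}.
\]
The characters of $W_2=\{\pm1\}^n\rtimes\mathfrak S_n$ are indexed by pairs $\lambda\vdash a$, $\mu\vdash n-a$. They are induced from $\{\pm1\}^n\rtimes(\mathfrak S_a\times\mathfrak S_{n-a})$. On the inducing subspace, $\sum_{\alpha>0}e_\alpha s_\alpha$ acts as the sum of the transpositions of $\mathfrak S_a\times\mathfrak S_{n-a}$. So
\[
f_\chi=\binom a2+c(\lambda)+\binom{n-a}2+c(\mu)+a(n-a),\qquad \chi(1)=\binom na\chi^\lambda(1)\chi^\mu(1).
\]
Also $\chi(w_0)$ is $\chi^\lambda(w_0)\chi^\mu(w_0)$ times the number of $w_0$-stable subsets of size $a$. There are $\binom lj$ of these when $a=2j$. If $n$ is even there are none of odd size. If $n$ is odd, the sizes $2j$ and $n-2j$ contribute equally, which cancels the factor $2^{n-2l}$. This proves the formula.

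The polynomial $A_n$ is monic of degree $\binom n2$, so the $j$th term of the formula has degree $d-j(n-2j)$. The leading coefficient of $E(\cS_P)$ is therefore $1$ for $n$ odd and $2$ for $n$ even. As $\cS_P$ is smooth of pure dimension $d$, this is the number of its components.

Finally let $\varsigma\in\C[\mathfrak S_n]$ be the sum of all transpositions. At $q=\exp(\varepsilon)$, the value of $q^{-N/2}A_n$ is the trace of $w_0\exp(\varepsilon\varsigma/2)$ in the regular representation. The permutation $w_0$ has $l!$ factorizations into $l$ transpositions and no shorter ones. So $A_n/(q-1)^l$ tends to $n!/2^l$ as $q\to1$, and the Euler characteristic of $\cS_P$ is $\sum_j\binom lj\,n!/2^l=n!$.
\end{proof}

The first cases of Theorem~\ref{stokes} are
\begin{align*}
n=3:&\quad q^2+4q+1,\\
n=4:&\quad 2\,(q^4+2q^3+6q^2+2q+1),\\
n=5:&\quad q^8+2q^7+8q^6+34q^5+30q^4+34q^3+8q^2+2q+1 .
\end{align*}
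For $n=3$, and for each component when $n=4$, these are the polynomials of \cite{LMN} and \cite{LM} for a torus with one and two punctures.

When $n=3$ the variety $\cS_P$ is a smooth cubic surface $a^2+b^2+c^2-abc=\text{const}$. Its quotient by the Klein four-group of sign changes has $E$-polynomial $q^2+q+1$. Each of the three involutions fixes one orbit of two points, with age $1$. So the stringy $E$-polynomial of the quotient is again $q^2+4q+1$. This is the mirror symmetry of $\SL_2$ and $\PGL_2$ on a punctured torus, and Theorem~\ref{stokes} extends it to Stokes matrices of every size.

\end{document}
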